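# Primal-Dual Survivable Network Design in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm for survivable network design with arbitrary pairwise edge-connectivity requirements of at most $k$. On an input of size $m$ it runs in $k\,m^{1+o(1)}/\varepsilon$ time and has approximation ratio $(2+\varepsilon)H_k$, where $H_k$ is the $k$th harmonic number. Up to $\varepsilon$, this is the classical guarantee of the primal-dual method, whose fastest known implementation needs quadratic time even for $k=2$. The main step is an almost-linear time $(2+\varepsilon)$-approximation for raising the connectivity of a list of pairs by one. We run the primal-dual method in logarithmically many epochs. In each epoch, the graph is replaced by small networks that preserve exactly the cuts the epoch needs.

## 1 Introduction

Survivable network design asks for a cheapest network that tolerates edge failures. The input is an undirected multigraph $G$ on $n$ vertices, nonnegative edge costs, and a list of pairs $(s,t)$ with integer requirements $r(s,t)\le k$. The goal is a minimum-cost subgraph with $r(s,t)$ edge-disjoint paths between each pair. Each edge may be bought only once.

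The first approximation algorithm was the primal-dual method of Williamson, Goemans, Mihail and Vazirani [20]. Goemans et al. [10] improved its ratio to $2H_k$. Jain [14] then obtained ratio $2$ by iterative rounding, which solves a long sequence of linear programs and remains slow with approximate solvers [8]. The fastest algorithm we know for the general problem is the primal-dual implementation of Gabow, Goemans and Williamson [9]. It is stated with ratio $2k-1$ and takes $O(k^2n^2+kn^2\sqrt{\log\log n})$ time.

Faster algorithms are known in special cases. The case $k=1$ is Steiner forest [2, 11], which has a near-linear time $(2+\varepsilon)$-approximation [5]. When every pair of vertices has requirement $k$, Chalermsook et al. [4] obtain ratio $2+\varepsilon$ in $\tilde O((m+k^2n^{3/2})/\varepsilon^2)$ time, and Zhou [21] obtains ratio $2$ in $\tilde O(km+k^4n)$ time. Both use arborescence packings, and so depend on the requirement being uniform. Chalermsook et al. raise the goal of fast algorithms for general requirements. To our knowledge, no subquadratic constant-factor approximation was known there, even for sparse graphs and requirements in $\{0,1,2\}$.

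In this paper we remove the quadratic barrier for the primal-dual guarantee. For $k=n^{o(1)}$ our running time is almost linear. We do not reach Jain's ratio, and our time grows linearly with $k$. Removing either limitation remains open.

Our proof uses several earlier ideas. The dual growth is that of [20], and our pruning rule is a variant of the clean-up step of [9]. Halo families are standard in connectivity augmentation [16]. Lenzen and Patt-Shamir [15] batch the growth for Steiner forest at a loss of $\varepsilon$, although they batch by radius. Replacing a fixed graph by small equivalents for a batch of operations is a technique from offline dynamic algorithms [7, 17]. We also use the maximal isolating cuts of He, Huang and Saranurak [13]. The new ingredients are the epoch scheme and the construction of equivalents of total linear size. For a single terminal set, related cut structure appears in the connectivity carcass [6]. Here many pairs of different connectivities must be handled at once.

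Let $m$ be the total number of vertices, edges and pairs in the input, and let $0<\varepsilon\le1$. We prove the following.

**Theorem 1.** *There is a deterministic algorithm for survivable network design that runs in $k\,m^{1+o(1)}/\varepsilon$ time and returns a solution of cost at most $(2+\varepsilon)H_k$ times the optimum of the cut LP.*

Theorem 1 follows from a result on augmentation, whose running time does not depend on the connectivities involved. For a common terminal set this problem is known as Steiner connectivity augmentation [12].

**Theorem 2.** *Given a multigraph $F$, a set $D$ of vertex pairs, and a set $E$ of links with nonnegative costs, one can deterministically find links whose addition to $F$ increases the edge connectivity of every pair in $D$. Their cost is at most $2+\varepsilon$ times the optimum of the cut LP, and the running time is $m^{1+o(1)}/\varepsilon$.*

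We assume that instances are feasible and that arithmetic on costs takes unit time. We use two subroutines. One computes a maximum flow in a directed network with polynomially bounded integer capacities. The other computes a Gomory–Hu tree: a tree on the vertices in which deleting any edge $xy$ splits the vertices into a minimum $x$–$y$ cut, whose value is the weight of $xy$.

Let $\tau(m)\ge m$ bound the time of both subroutines on inputs of size $O(m)$. Deterministically, $\tau(m)=m^{1+o(1)}$ [3, 1]; the second task also reduces to polylogarithmically many flows [19]. The precise time in Theorem 2 is $O(\varepsilon^{-1}\tau(m)\log^2m)$. Independent flow problems of total size $O(m)$ are solved by one call on their disjoint union.

Section 2 reduces both theorems to the construction of equivalent networks. Section 3 determines how the relevant cuts divide the terminals, and Section 4 uses this to build the equivalents. Routine proofs are in Appendix A.

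## 2 Primal-Dual Framework

Fix an instance $(F,D,E)$ of Theorem 2 on vertex set $V$. An edge or link *crosses* a set if it has exactly one end in it. Let $d(X)$ count the edges of $F$ crossing $X$, and let $\lambda(s,t)$ be the edge connectivity of $s$ and $t$ in $F$. An *$s$–$t$ mincut* is a set $X$ with $s\in X$, $t\notin X$ and $d(X)=\lambda(s,t)$. Recall that $d(X)+d(Y)$ is at least both $d(X\cap Y)+d(X\cup Y)$ and $d(X\setminus Y)+d(Y\setminus X)$.

Let $\mathcal F$ consist of all $s$–$t$ mincuts for $(s,t)\in D$, together with their complements. We call these sets *members*. A link set is feasible exactly when it crosses every member. The cut LP minimizes $c\cdot x$ over $x\ge0$, subject to weight at least $1$ crossing each member. Its dual maximizes $\sum_X\pi_X$ over $\pi\ge0$, subject to the members crossed by each link $e$ having total value at most $c_e$. A link is *tight* if its constraint holds with equality.

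The reduction from Theorem 1 is that of Goemans et al. [10].

*Proof of Theorem 1 from Theorem 2.* Let $x^*$ be optimal for the cut LP of the network design instance. Thus $0\le x^*\le1$, and every cut separating a pair $(s,t)$ has $x^*$-weight at least $r(s,t)$.

Start with $F$ empty. For $\Delta=k,\dots,1$, let $D$ contain the pairs with $r(s,t)-\lambda(s,t)=\Delta$, found with a Gomory–Hu tree. Apply Theorem 2 with the unbought edges as links, and add the result to $F$. Afterwards every pair lacks at most $\Delta-1$ paths.

In round $\Delta$, a member for the pair $(s,t)$ is crossed by exactly $r(s,t)-\Delta$ bought edges. Since $x^*\le1$, the links crossing it have $x^*$-weight at least $\Delta$. So $x^*/\Delta$ is feasible for this round, which therefore costs at most $(2+\varepsilon)\,c\cdot x^*/\Delta$. Summing over $\Delta$ gives the theorem. ∎

### 2.1 Equivalent Networks

A *core* is an inclusion-minimal member. A component of $F$ is *idle* if it contains no endpoint of a pair. For $A\subseteq E$, let $\mathcal F_A$ be the family of members that no link of $A$ crosses. The following facts are standard, and are proved in Appendix A.

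**Lemma 1.** *Let $X$ and $Y$ be members.*

1. *Either $X\cap Y$ and $X\cup Y$ are members, or $X\setminus Y$ and $Y\setminus X$ are members.*
2. *Every core is contained in $X$ or disjoint from $X$.*
3. *Every idle component is contained in $X$ or disjoint from $X$, and adding or removing it gives a member.*
4. *$\mathcal F_A$ is the family of the instance $(F+A,D_A)$, where $D_A$ contains the pairs whose connectivity is the same in $F$ and $F+A$.*

By part 4, the first three parts also apply to each $\mathcal F_A$.

The *halo* of a core $C$ is the family of members that contain $C$ and no other core. If $X$ and $Y$ are in the halo, then $X\setminus Y$ contains no core, so part 1 shows that $X\cap Y$ is in the halo.

**Definition 1.** An *equivalent* of a core $C$ is a digraph on a vertex set $U\cup\{\omega\}$. Here $C\subseteq U\subseteq V$, the set $U$ avoids the idle components, and $\omega$ is a new vertex. We require that the halo members avoiding the idle components are exactly the sets $X$ with $C\subseteq X\subseteq U$ that no arc leaves.

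An equivalent turns the search for a smallest halo member containing given vertices into a reachability computation.

### 2.2 Growing the Dual

We maintain a dual solution $\pi$, initially zero, and a set $A$ of tight links, initially empty. While $\mathcal F_A$ is nonempty, we run an *epoch*.

Let $B$ be the value of $A$ at the start of the epoch. Compute the cores of $\mathcal F_B$, say $a$ of them, and their equivalents. Within the epoch, halos and idle components refer to $(F+B,D_B)$. Each core starts a *moat*, a vertex set that is initially the core itself and is marked *growing*. Repeat the following until $\lceil\varepsilon a/3\rceil$ moats have *stalled*.

1. Raise $\pi_M$ at unit rate for all growing moats $M$, until some link $e$ crossing a growing moat $M$ is tight. Let $v$ be the end of $e$ outside $M$.
2. Look for the smallest set $M'\supseteq M\cup\{v\}$ in the halo of the core that started $M$.
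3. If $M'$ exists and is disjoint from the other moats, add $e$ to $A$ and replace $M$ by $M'$. This is an *extension*. Otherwise $M$ stalls: it stops growing, and we record $e$ as its *exit*.

Then *close* the epoch. Draw an arc from each stalled moat to the moat containing the outer end of its exit, if there is such a moat. Every outdegree is at most one, so the directed cycles are disjoint. Omit one arc from each cycle, and add to $A$ the exits of all stalled moats except those whose arcs were omitted.

**Lemma 2.** *Until an epoch closes, its moats are exactly the cores of $\mathcal F_A$. After it closes, $\mathcal F_A$ has at most $(1-\varepsilon/6)a$ cores. Given equivalents of total size $O(m)$, the epoch takes $O(m\log m)$ time.*

*Proof.* We maintain the first claim together with two invariants: each moat is in the halo of its starting core, and each link of $A\setminus B$ lies inside one moat.

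Consider an extension. No link of $A+e$ crosses $M'$ or any of the other moats, so these disjoint sets belong to $\mathcal F_{A+e}$. Any $Y\in\mathcal F_{A+e}$ contains an old moat and splits none. If $M$ is the only one it contains, then $Y$ is in the halo and contains $v$, so $Y\supseteq M'$. Hence the new moats are exactly the new cores.

Now let $Y$ be a core after the closing. It contains a moat and splits none. Suppose it contains just one moat $M$, and that $M$ is stalled.

- If the exit of $M$ was added, then $Y$ is a halo member containing $M$ and the outer end of the exit. It also avoids the other moats. Since moats only grow, $M$ would not have stalled.
- If the arc of $M$ was omitted, the exit of its predecessor on the cycle was added. Then $Y$ meets a second moat.

Both cases are impossible. So every new core contains a growing moat or two stalled moats. With $s\ge\varepsilon a/3$ stalled moats, there are at most $a-s/2$ new cores.

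For the running time, consider step 2. If $v$ lies in an idle component $W$, then $M'=M\cup W$, and step 3 succeeds exactly when $v$ is in no moat. Otherwise search the equivalent from $v$, skipping the vertices of $M$. The set $M'$ exists exactly when $v\in U$ and the search does not reach $\omega$, and it then consists of $M$ and the vertices reached. A successful search absorbs everything it visits, and each moat has at most one failed search. So each equivalent is traversed at most twice.

For step 1, keep the links in a heap, keyed by the time at which they would become tight. A key changes only when an end of the link first enters a moat or that moat stalls. This happens $O(1)$ times per link. ∎

### 2.3 Pruning

Call each extension and each closing a *step*. Let $A_\sigma$ be the value of $A$ after $\sigma$ steps, and let $\mathcal M_\sigma$ be the set of cores of $\mathcal F_{A_\sigma}$. By Lemma 1(2), the family $\mathcal C=\bigcup_\sigma\mathcal M_\sigma$ is laminar.

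A core remains a core until an added link crosses it. So each $C\in\mathcal C$ belongs to $\mathcal M_\sigma$ exactly for $\sigma$ in an interval $\mathrm{birth}(C)\le\sigma<\mathrm{death}(C)$. By minimality of cores,
$$\mathrm{death}(O)\le\mathrm{birth}(C)<\mathrm{death}(C)\qquad\text{whenever } O\subsetneq C \text{ and } O,C\in\mathcal C. \tag{1}$$

Each link $e\in A$ was added, at a step $\mathrm{step}(e)$, on behalf of a moat that it crosses. We call this moat its *owner*. The owner dies at $\mathrm{step}(e)$, and no set owns two links.

The *children* of $C\in\mathcal C\cup\{V\}$ are the maximal sets of $\mathcal C$ properly contained in $C$, together with the remaining single vertices of $C$. Let $\Phi_C$ be the graph on these children formed by the links of $A$ that join two different children. By (1), every set of $\mathcal C$ properly containing the owner of $e$ contains both ends of $e$. So if $e\in\Phi_C$, one of its two end nodes is its owner. Direct $e$ away from the owner.

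If the head of $e$ is a set of $\mathcal C$, it dies no later than $\mathrm{step}(e)$. Thus all links of a directed cycle would be added in a single closing, which we excluded. Since outdegrees are at most one, $\Phi_C$ is a forest.

We choose the output $J\subseteq A$ from the top down. Keep every link of $\Phi_V$. For $C\in\mathcal C$, the kept links crossing $C$ have already been determined, and their ends in $C$ are the *ports* of $C$. Call $e\in\Phi_C$ *spare* if the component of its owner in $\Phi_C-e$ includes

- every child containing a port of $C$, and
- every child $Z\in\mathcal C$ with $\mathrm{death}(Z)\ge\mathrm{step}(e)$.

If $\Phi_C$ has spare links, discard one of largest step. Keep all its other links. Appendix A shows that this procedure takes $O(m\log m)$ time per epoch.

**Lemma 3.** *The set $J$ crosses every member of $\mathcal F$.*

*Proof.* We prove the following for each $C\in\mathcal C$, from the bottom up.

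> $(*)$ If a member $X\subseteq C$ is crossed by no link of $J$ inside $C$, then $X$ contains all ports of $C$.

Let $C\in\mathcal C\cup\{V\}$, and let $X$ satisfy the hypothesis of $(*)$. Take a child $Z\in\mathcal C$. By Lemma 1(1), one of the pairs $(X\cap Z,\;X\cup Z)$ and $(Z\setminus X,\;X\setminus Z)$ consists of members. By $(*)$ for $Z$, the first set of that pair contains all ports of $Z$. Replacing $X$ by the second set therefore moves no port of $Z$, and no vertex outside $Z$, across the cut.

Doing this for each child in $\mathcal C$ gives a member $X'\subseteq C$ that is a union of children. No kept link of $\Phi_C$ crosses $X'$, and $X'$ contains the same ports of $C$ as $X$.

If $C=V$, then no link of $A$ crosses $X'$. This is impossible, so the lemma follows once $(*)$ is proved.

Let $C\in\mathcal C$. If no link of $A_{\mathrm{birth}(C)}$ crosses $X'$, then $X'=C$ because $C$ is a core, and we are done. Otherwise, any such link lies in $\Phi_C$, since it does not cross $C$. It must be the discarded link $e$.

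Then $X'\subsetneq C$ is a member of $\mathcal F_{A_{\mathrm{step}(e)-1}}$, so it contains a core of that family. By (1), $X'$ contains a child $Z\in\mathcal C$ with $\mathrm{death}(Z)\ge\mathrm{step}(e)$. Since $e$ is spare, kept links connect $Z$ to every child containing a port of $C$. All those children therefore lie in $X'$. ∎

Write $\deg(X)$ for the number of links of $J$ crossing $X$.

**Lemma 4.** *For every $\sigma$, we have $\sum_{M\in\mathcal M_\sigma}\deg(M)\le2|\mathcal M_\sigma|$.*

*Proof.* Call $Z\in\mathcal C$ *live* if $\mathrm{death}(Z)>\sigma$. By (1), the live sets are closed under taking supersets in $\mathcal C$, and the minimal live sets are those of $\mathcal M_\sigma$.

Let $C$ be $V$ or a live set outside $\mathcal M_\sigma$. Consider the graph formed by the live children of $C$ and the kept links between them, and let $K$ be one of its components. A link of $\Phi_C$ with a live head was added after step $\sigma$, so its owner is live. Hence every kept link of $\Phi_C$ incident to $K$ has its owner in $K$. There are at most $|K|$ such links, and $|K|-1$ of them lie within $K$. Thus
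$$\sum_{Z\in K}(\deg(Z)-2)=p_K+q_K-2,$$
where $p_K$ counts the links of $J$ that cross $C$ and have an end in $K$, and $q_K\in\{0,1\}$ counts the kept links of $\Phi_C$ leaving $K$.

For $C=V$, every $p_K$ is zero, so the sum of $\deg(Z)-2$ over the live children is at most $0$. For $C\ne V$, we claim that
$$\sum_{Z\text{ live child of }C}(\deg(Z)-2)\le\deg(C)-2. \tag{2}$$
There is at least one component, and $\sum_Kp_K\le\deg(C)$. So (2) can fail only if there is exactly one component $K$, with $p_K=\deg(C)$ and $q_K=1$.

In that case let $e$ be the kept link leaving $K$. We have $\mathrm{step}(e)>\sigma$, and $K$ includes all live children and all children containing ports. So $e$ is spare, and some link $e'$ with $\mathrm{step}(e')\ge\mathrm{step}(e)$ was discarded. The owner of $e'$ is live, hence in $K$. But $q_K=1$ means that every node of $K$ already owns a kept link, a contradiction.

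Applying (2) repeatedly, from the children of $V$ down to $\mathcal M_\sigma$, gives $\sum_{M\in\mathcal M_\sigma}(\deg(M)-2)\le0$. ∎

This completes the reduction.

**Lemma 5.** *Suppose that the cores of any instance, and equivalents of total size $O(m)$, can be computed in $O(\tau(m)\log m)$ time. Then Theorem 2 holds with running time $O(\varepsilon^{-1}\tau(m)\log^2m)$.*

*Proof.* By Lemma 2 there are $O(\varepsilon^{-1}\log m)$ epochs. Each finds $D_A$ with a Gomory–Hu tree of $F+A$ and then computes the equivalents. This gives the time bound, and $J$ is feasible by Lemma 3.

The dual solution stays feasible. Every link of $J$ is tight, so $c(J)=\sum_X\pi_X\deg(X)$. While the dual is rising in an epoch with $a$ moats, this sum grows at rate at most $2a$, by Lemmas 2 and 4. Meanwhile $\sum_X\pi_X$ grows at rate at least $(1-\varepsilon/3)a$. Therefore
$$c(J)\le\frac{2}{1-\varepsilon/3}\sum_X\pi_X\le(2+\varepsilon)\sum_X\pi_X,$$
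and weak duality finishes the proof. ∎

It remains to construct the cores and their equivalents.

## 3 Cores and Legs

From now on $(F,D)$ is the instance at the start of an epoch, with its idle components deleted. By Lemma 1(3), the remaining members are exactly the old members that avoid those components.

We repeatedly use the following inequality.
$$\text{If } Y \text{ is an } s\text{–}t \text{ mincut and } t\notin X, \text{ then } d(X\cap Y)\le d(X). \tag{3}$$
Indeed, $X\cup Y$ separates $s$ from $t$, so $d(X\cup Y)\ge d(Y)$, and submodularity applies.

### 3.1 Cores

We first choose canonical endpoints for the pairs. For a set $R$ of *terminals* and $x\in R$, write $\Lambda(x)=\max_{z\in R\setminus\{x\}}\lambda(x,z)$.

**Lemma 6.** *In $O(\tau(m)\log m)$ time we can replace $D$, without changing $\mathcal F$, by pairs on a terminal set $R$ with the following properties. Every component of $F$ contains a terminal, and every terminal $x$ belongs to a pair of connectivity $\Lambda(x)$.*

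*Proof.* For $j\ge0$, the *$j$-class* of $s$ consists of $s$ and the vertices $v$ with $\lambda(s,v)>j$. The $j$-classes are the components formed by the Gomory–Hu tree edges of weight greater than $j$.

Process the pairs in nonincreasing order of connectivity, maintaining the classes by union–find. For a pair of connectivity $j$, treat each endpoint $s$ as follows. If its $j$-class has no terminal, make $s$ a terminal. Then replace $s$ by a terminal of that class.

No cut of value at most $j$ splits a $j$-class, so the new pair has the same mincuts as the old one. Classes lie within components, so each component receives a terminal.

Suppose $x$ becomes a terminal for a pair of connectivity $j$. Its $j$-class contains no earlier terminal. It receives no later one, because classes only grow as $j$ decreases. Hence $\Lambda(x)=j$. ∎

Next we contract the Gomory–Hu tree to a tree $T$ on $R$. Process its edges in nonincreasing order of weight, and contract each one unless both of its current ends already contain a terminal. This partitions $V$ into *bags*, one per terminal.

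For an edge $xy$ of $T$, let $w(xy)$ be its weight, and let $S(x,y)$ be the union of the bags on the side of $x$. This edge was a lightest edge on the original tree path between $x$ and $y$. So $S(x,y)$ is an $x$–$y$ mincut of value $w(xy)$. It follows that the connectivity of any two terminals is the minimum weight on their path in $T$.

Let $N(x,y)$ denote the smallest $x$–$y$ mincut, and call $X\cap R$ the *trace* of $X$. A terminal $x$ is *exposed* if some set with trace $\{x\}$ has cut value at most $\Lambda(x)$. Any such set is an $x$–$y$ mincut for every terminal $y$ with $\lambda(x,y)=\Lambda(x)$. Consequently $N(x,y)$ has trace $\{x\}$ and is the same set for all these $y$. We call it $C_x$.

**Lemma 7.** *Every mincut between two terminals contains an exposed terminal. The cores are the sets $C_x$ for exposed $x$, and a member containing such an $x$ contains $C_x$.*

*Proof.* Among the mincuts between terminals that lie inside the given one, choose $Y$ with the fewest terminals. Say $Y$ is an $s$–$t$ mincut. Suppose it contains two terminals $x$ and $x'$, and let $X$ be the side of a mincut between them that avoids $t$. By (3), $X\cap Y$ is also a mincut between them, and it has fewer terminals than $Y$. So $Y$ has trace $\{s\}$. Since $d(Y)=\lambda(s,t)\le\Lambda(s)$, the terminal $s$ is exposed.

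Each $C_x$ is a member, by Lemma 6. Let $Y$ be a member containing an exposed terminal $x$, say an $s$–$t$ mincut with $s,t\in R$. Since $t\notin C_x$, (3) gives $d(C_x\cap Y)\le d(C_x)$. Minimality of $C_x$ implies $C_x\subseteq Y$.

Thus every member contains some $C_x$. These sets have distinct singleton traces, so they are exactly the cores. ∎

### 3.2 Legs

We will show that the traces of the members of a halo are prefixes of a single path in $T$. To find these paths we need some local information.

Order the neighbors of each terminal $y$ in $T$ by nonincreasing edge weight, breaking ties once and for all. For a neighbor $y'$, let $\Gamma(y,y')$ be the set of neighbors of $y$ in $T$ that lie in $N(y,y')$.

**Lemma 8.** *If $\Gamma(y,y')$ is empty, then $y$ is exposed. In $O(\tau(m))$ time we can compute all cores, and the sets $\Gamma(y,y')$ for the first two neighbors $y'$ of every terminal $y$.*

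*Proof.* Let $N=N(y,y')$. For a neighbor $z$ of $y$, put $Z=S(z,y)$, so that $V\setminus Z$ is a $y$–$z$ mincut.

If $z\notin N$, then (3) gives $d(N\setminus Z)\le d(N)$, so $N$ is disjoint from $Z$. If instead $z$ lies in a $y$–$y'$ mincut $X$, then (3) applied to $V\setminus X$ gives $d(X\cup Z)\le d(X)$. Since $y'\notin Z$, the set $X\cup Z$ is again a $y$–$y'$ mincut.

Let $F_y$ be obtained from $F$ by contracting each $S(z,y)$ to a vertex. By the two observations, the smallest $y$–$y'$ mincut in $F_y$ is
$$N\cup\bigcup_{z\in\Gamma(y,y')}S(z,y).$$
One maximum flow in $F_y$ therefore reveals $\Gamma(y,y')$.

If $\Gamma(y,y')$ is empty, the flow reveals $N$ itself, which lies in the bag of $y$. Since $d(N)\le\Lambda(y)$, the terminal $y$ is exposed. Conversely, if $y$ is exposed and $y'$ is its first neighbor, then $N=C_y$ and $\Gamma(y,y')$ is empty. So we find all cores.

An edge of $F$ survives in $F_y$ exactly when $y$ lies on the path in $T$ between the bags of its ends. The graphs $F_y$ therefore have $|F|+\sum_{xy\in T}w(xy)$ edges in total, and can be built by walking these paths. After rooting $T$, the weight of each edge is at most the degree in $F$ of its lower terminal. So the total size is $O(m)$. ∎

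Starting from an exposed terminal $x_0$, walk in $T$ as follows. Let $x_1$ be the first neighbor of $x_0$. For $i\ge1$, let $x_{i+1}$ be the first neighbor of $x_i$ other than $x_{i-1}$. *Accept* $x_i$ if it is not exposed, $x_{i+1}$ exists, and
$$\Gamma(x_i,x_{i+1})=\{x_{i-1}\}.$$
Stop at the first terminal that is not accepted. The *leg* of $x_0$ is the path consisting of $x_0$ and the accepted terminals.

**Lemma 9.** *Every terminal lies on at most two legs. The trace of every member of the halo of $C_{x_0}$ is a prefix of the leg of $x_0$.*

*Proof.* An exposed terminal lies only on its own leg. An accepted terminal is followed by one of its first two neighbors. That choice determines its predecessor through $\Gamma$, and by repetition determines the whole walk back to its start. This proves the first claim.

Let $X$ be in the halo. By Lemma 7, its only exposed terminal is $x_0$. The set $X$ is an $s$–$t$ mincut for some terminals $s$ and $t$. Root $T$ at $t$, and let $x_0=y_0,y_1,\dots,y_\ell=t$ be the path to the root.

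*The trace lies on this path.* Take $y\in X\cap R$ with parent $y'$. Since $t\notin S(y,y')$, (3) shows that $S(y,y')\cap X$ is a $y$–$y'$ mincut. By Lemma 7 it contains an exposed terminal, which must be $x_0$. So $y$ is an ancestor of $x_0$, or $x_0$ itself.

For $y_h\in X$, write $Y_h=S(y_h,y_{h+1})\cap X$. We have just seen that $d(Y_h)=w(y_hy_{h+1})$.

*The trace is a prefix of the path.* Let $y_h\in X$ with $h\ge1$. We claim:

> $(**)$ There is no terminal $z\notin X$ for which $S(y_h,y_{h-1})$ is a $y_h$–$z$ mincut.

Otherwise, (3) shows that $Y_h\cap S(y_h,y_{h-1})$ has cut value at most $d(Y_h)\le\Lambda(y_h)$. Its trace is $\{y_h\}$, so $y_h$ would be exposed.

Taking $z=y_{h-1}$ in $(**)$ gives $y_{h-1}\in X$. Hence $X\cap R=\{y_0,\dots,y_p\}$ for some $p<\ell$.

*The walk follows this prefix.* Let $1\le h\le p$, and let $z$ be a child of $y_{h-1}$ that is not on the path. Then $z\notin X$. If $w(zy_{h-1})\ge w(y_{h-1}y_h)$, then $\lambda(y_h,z)=w(y_{h-1}y_h)$, contradicting $(**)$. So $y_h$ is the unique heaviest neighbor of $y_{h-1}$, apart from $y_{h-2}$ when $h\ge2$. The walk therefore reaches $x_h=y_h$, provided the earlier terminals were accepted.

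It remains to check that $y_h$ is accepted. It is not exposed. The terminal $x_{h+1}$ exists because $y_{h+1}$ is a candidate, and
$$w(y_hx_{h+1})\ge w(y_hy_{h+1})=d(Y_h).$$
The trace of $Y_h$ is $\{y_0,\dots,y_h\}$, which excludes $x_{h+1}$. So $Y_h$ is a $y_h$–$x_{h+1}$ mincut and contains $N(y_h,x_{h+1})$. This gives $\Gamma(y_h,x_{h+1})\subseteq\{y_{h-1}\}$. The set is nonempty by Lemma 8, so $y_h$ is accepted. ∎

## 4 Constructing the Equivalents

The legs determine the possible traces of a halo. We next confine its other vertices to a small region.

For $P\subseteq R$, consider the sets with trace $P$ that have minimum cut value. They are closed under union, so there is a largest one, $U(P)$. The *volume* of a vertex set is its size plus the sum of its degrees in $F$.

**Lemma 10.** *If $X$ has minimum cut value among the sets with its trace, and this trace is contained in $P$, then $X\subseteq U(P)$. The sets $U(L)$, over all legs $L$, have total volume $O(m)$ and can be computed in $O(\tau(m)\log m)$ time.*

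Once the legs are split into two classes of disjoint paths, this is the divide and conquer algorithm of He, Huang and Saranurak [13]. Appendix A gives the proof in the form needed here.

Members of one halo can have different cut values, since they may be mincuts for different pairs. Arcs added along the leg will cancel these differences, so that a single flow describes the whole halo.

**Lemma 11.** *The cores, and equivalents of total size $O(m)$, can be computed in $O(\tau(m)\log m)$ time.*

*Proof.* Compute the cores, the legs, and the sets $U(L)$ by Lemmas 6–10. Fix a leg $L=(x_0,\dots,x_p)$, and put $\mu=|F|$. Let $f_i$ be the largest connectivity of a pair separated by $\{x_0,\dots,x_i\}$, with $f_i=-1$ if no pair is separated. Sweeping each leg with a heap of pairs finds all these values in $O(m\log m)$ total time, since each terminal lies on at most two legs.

Contract $V\setminus U(L)$ to a sink $\omega$, and write $x_{p+1}=\omega$. Replace every remaining edge by two opposite arcs of capacity one. Then add

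- an arc $x_i\to x_{i+1}$ of capacity $\mu-f_i$, for $0\le i\le p$;
- an arc $x_{i+1}\to x_i$ of capacity $\mu+1$, for $0\le i<p$.

Consider a set $X$ with $x_0\in X\subseteq U(L)$. Its trace is contained in $L$. If the trace is not a prefix, an arc of capacity $\mu+1$ leaves $X$. If the trace is $\{x_0,\dots,x_i\}$, the total capacity leaving $X$ is
$$d(X)+\mu-f_i.$$
We have $d(X)\ge f_i$, with equality exactly when $X$ is a member. So every $x_0$–$\omega$ cut has capacity at least $\mu$. Those of capacity $\mu$ are exactly the members inside $U(L)$ whose trace is a nonempty prefix of $L$.

Each such member is in the halo of $C_{x_0}$, because $x_0$ is the only exposed terminal on $L$. Conversely, a halo member has a prefix as its trace, by Lemma 9. It is a mincut for a pair of terminals, so it has minimum cut value for its trace and lies in $U(L)$ by Lemma 10. In particular, $C_{x_0}$ is a cut of capacity $\mu$. The minimum cuts of the network are therefore exactly the members of the halo.

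Compute a maximum flow from $x_0$ to $\omega$. The minimum cuts are precisely the sets that contain $x_0$, avoid $\omega$, and have no leaving residual arc [18]. The residual digraph is thus an equivalent of $C_{x_0}$. By Lemma 10 these networks have total size $O(m)$, so one flow computation handles them all. ∎

Lemmas 5 and 11 prove Theorem 2, and with it Theorem 1.

## A Omitted Proofs

*Proof of Lemma 1.* Let $f(X)$ be the largest connectivity of a pair of $D$ separated by $X$, or $-\infty$ if there is none. Then $f\le d$, with equality exactly on members.

(1) Consider the four corners $X\cap Y$, $X\setminus Y$, $Y\setminus X$ and $V\setminus(X\cup Y)$. The value $f(X)$ is at most the larger $f$-value of the two corners on either side of $X$, and likewise for $Y$.

Suppose $X\cap Y$ has the smallest $f$-value among the corners. Then $f(X)\le f(X\setminus Y)$ and $f(Y)\le f(Y\setminus X)$, so
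$$d(X)+d(Y)\le f(X\setminus Y)+f(Y\setminus X)\le d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y).$$
Equality holds throughout, so both differences are members. The other three cases follow by complementing $X$, $Y$ or both.

(2) For a core $C$, part 1 shows that $C\cap X$ or $C\setminus X$ is a member. That set must equal $C$.

(3) If $W$ is idle, then $f(X\setminus W)=f(X\cup W)=f(X)$, while
$$d(X\setminus W)=d(X\cup W)=d(X)-d(X\cap W).$$
Since $f\le d$, we get $d(X\cap W)=0$, and both sets are members. As $W$ is connected, $X\cap W$ is empty or equal to $W$.

(4) An $s$–$t$ mincut of $F$ that $A$ does not cross has the same value in $F+A$. So the pair is in $D_A$, and the cut is still minimum. Conversely, for a pair in $D_A$, a mincut of $F+A$ has value $\lambda(s,t)$. It must therefore be a mincut of $F$ that $A$ does not cross. ∎

*Running time of pruning.* The laminar family $\mathcal C$ has $O(n)$ sets. We build its tree during the algorithm using union–find, scanning the initial cores of each epoch and the vertices added by each extension. This takes $O(m\log m)$ time per epoch. Lowest common ancestor queries then assign each link to its forest $\Phi_C$.

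Process the tree from the top down. After deciding which links of $\Phi_C$ to keep, walk up from both ends of each kept link and mark the nodes visited. Stop upon reaching a marked node or a child of $C$. Every node is marked at most once. When a set is processed, its marked children are exactly those that contain its ports.

The component of the owner of $e$ in $\Phi_C-e$ is a rooted subtree, and hence an interval in a depth-first order of $\Phi_C$. To test whether $e$ is spare, we check for marks and find the largest death time outside this interval. Prefix and suffix maxima do this in constant time per link. ∎

*Proof of Lemma 10.* For the first claim, $X\cap U(P)$ has the same trace as $X$, so its cut value is at least $d(X)$. By submodularity, $d(X\cup U(P))\le d(U(P))$. The union has trace $P$, so maximality gives $X\subseteq U(P)$.

Next, let $P_1,P_2,P_3$ be disjoint sets of terminals, and put $U_i=U(P_i)$. Let $U_i'$ be the part of $U_i$ outside the other two sets, and let $W=U_1\cap U_2\cap U_3$. Then
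$$\sum_i d(U_i)\ge\sum_i d(U_i')+d(W).$$
To see this, note that an edge counted twice on the right crosses two of the $U_i$, and an edge counted once crosses at least one. Since $U_i'$ has trace $P_i$, we have $d(U_i')\ge d(U_i)$, so $d(W)=0$. The set $W$ contains no terminal, while every component of $F$ contains one. Hence $W$ is empty. So for any family of disjoint terminal sets, the sets $U(P)$ have total volume $O(m)$.

Now root $T$ and order the legs by the depth of their topmost terminals. An earlier leg that meets $L$ must contain the topmost terminal of $L$. By Lemma 9 there is at most one such leg. Greedy coloring therefore splits the legs into two classes, each consisting of disjoint legs.

For each class, build a balanced binary tree whose leaves are its legs. Label each node by the union $P$ of the legs below it, and compute $U(P)$ from the top down. If the parent has label $P'$, the first claim gives $U(P)\subseteq U(P')$. At the root, take $P'=R$, so that $U(P')=V$.

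We may thus contract $V\setminus U(P')$ into a sink, merge the terminals of $P'\setminus P$ into that sink, and merge $P$ into a source. The largest source side of a minimum cut is $U(P)$. The size of this problem is proportional to the volume of $U(P')$.

Labels at one depth are disjoint, so the problems at each depth have total size $O(m)$. There are $O(\log m)$ depths, which gives the time bound. The volume bound follows by applying the three-set argument to each of the two classes. ∎
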